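\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper,marginratio={1:1},scale={0.72,0.74}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\cx}{\le_{\rm cx}}
\newcommand{\Var}{\operatorname{Var}}

\title[Sharp concentration of cover times]{Sharp concentration of cover times without reversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\tau$ be the cover time of a finite irreducible Markov chain, $m$ its mean and $H$ the largest mean hitting time. We prove that $\tau$ is smaller, in the convex order, than the sum of a Poisson$(m/H)$ number of exponential variables with mean $H$. In particular $\Var\tau\le 2mH$ and $\p(|\sqrt\tau-\sqrt m|\ge s\sqrt H)\le2e^{-s^2}$. Bounds of this order were known for reversible walks, with unspecified constants. Our comparison law is a limit of rescaled cover times of simple random walks, so the constants are optimal even in that case. The result extends to strong Markov processes, and to the completion time of any task which additional visits can only make easier.
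\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The cover time $\tau$ of a finite Markov chain is the time it needs to visit all its states. Write $m$ for the mean of $\tau$ and $H$ for the largest mean hitting time of one state from another. Aldous \cite{al1} proved in 1991 that $\tau/m\to1$ in probability along any sequence of chains such that $H/m\to0$. The size of the fluctuations was later bounded for random walks on undirected graphs. Following the work of Ding, Lee and Peres \cite{dlp}, which relates $m$ to the maximum of the Gaussian free field, Ding \cite{di} obtained exponential concentration on the scale $\sqrt{mH}$ for trees. Zhai \cite{zh} then treated all graphs. His theorem yields universal constants $c,C>0$ such that
\begin{equation}\label{zhai}
\p\big(|\tau-m|\ge\sqrt{\lambda mH}+\lambda H\big)\le Ce^{-c\lambda}\,,\qquad\lambda\ge0\,,
\end{equation}
and it also expresses the centering in terms of the free field. These proofs rest on the generalized second Ray--Knight theorem \cite{ekmrs}, and Zhai's uses a stochastic domination found independently by Lupu \cite{lu}. Both tools require reversibility. They leave open the question of whether (\ref{zhai}) holds in the generality of Aldous' theorem, for instance for random walks on directed graphs or for non-backtracking walks.

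We answer this question in the affirmative, and we find the optimal form of the inequality. For every finite irreducible chain, every initial law and every convex function $f$, we prove that
\begin{equation}\label{main}
\e f(\tau)\le\e f\big(H(\xi_1+\dots+\xi_N)\big)\,,
\end{equation}
where $N$ is Poisson with mean $m/H$, the $\xi_i$ are exponential with mean 1, and all these variables are independent. It follows that
\[\Var\tau\le2mH\qquad\mbox{and}\qquad\p\big(|\tau-m|\ge2\sqrt{\lambda mH}+\lambda H\big)\le2e^{-\lambda}\,,\quad\lambda\ge0\,.\]
For each value of the ratio $m/H$, inequality (\ref{main}) is asymptotically an equality along some sequence of simple random walks. To our knowledge, (\ref{main}) and these constants are new for reversible chains as well. Unlike \cite{dlp,di,zh}, we do not evaluate $m$.

The method is to view $\tau$ as the first passage time at $0$ of the conditional mean of the remaining time. Aldous \cite{al2} used this process to bound the variance of a hitting time in situations where it can only decrease. For cover times it is not monotone, since the chain may move away from the unvisited states. We show that it nevertheless stays in an interval of length $H$ which moves only downwards, and which it cannot leave by a jump. This is enough to run an induction in the convex order. The statements are gathered in Section \ref{results}. Section \ref{tools} contains the comparison lemmas and the construction of the interval, and the proofs are completed in Section \ref{proofs}.

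\section{Main results}\label{results}

Let $X=(X_t)$ be a time homogeneous Markov process with infinite lifetime on a state space $V$. Either time is discrete and $V$ is countable, or time is continuous and $X$ is a Hunt process. In the latter case we only use the right continuity of the paths, the strong Markov property and the usual measurability of entrance times. Finite chains, in discrete or continuous time, are the main examples. We denote by $\theta_t$ the shift operators, by $\p_x$ the law of $X$ started at $x$, and by $\p$ its law under an arbitrary initial distribution.

For $y\in V$, let $T_y=\inf\{t\ge0:X_t=y\}$. We fix a nonempty set $K\subset V$, finite or countable, we put
\begin{equation}\label{defH}
H=\sup_{x\in V,\,y\in K}\e_xT_y\,,
\end{equation}
and we assume that $0<H<\infty$. This holds with $K=V$ for any finite irreducible chain with at least two states. The cover time of $K$ is $\tau=\sup_{y\in K}T_y$.

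For integrable variables $Y$ and $Z$, we write $Y\cx Z$ if $\e f(Y)\le\e f(Z)$ for all convex $f:\mathbb R\to\mathbb R$. Let $(N_t)$ be a Poisson process with rate 1 and let $\xi_1,\xi_2,\dots$ be independent exponential variables with mean 1, independent of $(N_t)$. We define
\[S_a=S_a^H=H\sum_{i=1}^{N_{a/H}}\xi_i\,,\qquad a\ge0\,.\]
This is a compound Poisson process in the variable $a$, and
\begin{equation}\label{laplace}
\e S_a=a\,,\qquad\Var S_a=2aH\,,\qquad\e e^{qS_a}=\exp\Big(\frac{aq}{1-qH}\Big)\,,\quad q<1/H\,.
\end{equation}
One recognizes the law at time $H$ of Feller's branching diffusion $dZ_t=\sqrt{2Z_t}\,dB_t$ started at $a$.

\begin{thm}\label{cover}
Let $m=\e\tau$. If $m<\infty$, which is always the case when $K$ is finite, then
\[\tau\cx S_m\,.\]
If $m=\infty$, then $\tau=\infty$ almost surely.
\end{thm}

\begin{corollary}\label{tails}
If $m<\infty$, then $\Var\tau\le2mH$ and
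\begin{align}
\p(\tau\ge t)&\le\exp\big(-(\sqrt t-\sqrt m)^2/H\big)\,,\qquad t\ge m\,,\label{up}\\
\p(\tau\le t)&\le\exp\big(-(\sqrt m-\sqrt t)^2/H\big)\,,\qquad 0\le t\le m\,.\label{low}
\end{align}
\end{corollary}

\noindent The tail bound of the introduction follows, since $|\sqrt\tau-\sqrt m|<\sqrt{\lambda H}$ implies $|\tau-m|<2\sqrt{\lambda mH}+\lambda H$. When $X$ has continuous paths, $\tau$ is also the cover time of the closure of $K$. The results therefore apply to diffusions on real trees or fractals, as soon as the mean hitting times of points are bounded.

The next theorem shows that no smaller law can be used in Theorem \ref{cover}, whatever the ratio $m/H$.

\begin{thm}\label{sharp}
Let $\lambda>0$. There are finite connected simple graphs $G_n$, each with a starting vertex, with the following property. If $\tau_n$, $m_n$ and $H_n$ refer to the simple random walk on $G_n$, with $K$ the whole vertex set, then $m_n/H_n\to\lambda$, and $\tau_n/H_n$ converges to $S^1_\lambda$ in law and with all its moments.

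Consequently, for simple random walks on graphs, the constant $2$ in $\Var\tau\le2mH$ cannot be lowered. Moreover, neither $(\ref{up})$ nor $(\ref{low})$ remains true with a right hand side $C\exp(-c(\sqrt t-\sqrt m)^2/H)$, where $C$ and $c>1$ are universal.
\end{thm}

Covering is one instance of a general class of stopping times, for which the proof is the same. A \emph{word} is a finite, possibly empty, sequence of elements of $K$. We define the time $T_w$ at which the letters of $w$ have been visited in the prescribed order by
\begin{equation}\label{words}
T_\varnothing=0\,,\qquad T_{yw}=T_y+T_w\circ\theta_{T_y}\,,\quad y\in K\,.
\end{equation}

\begin{definition}\label{task}
A task is a finite nonempty set $A$ of words. Its completion time is $\tau_A=\min_{w\in A}T_w$.
\end{definition}

\noindent If $K$ is finite and $A$ is the set of all orderings of $K$, then $\tau_A$ is the cover time. In order to count repeated visits in discrete time, we also allow the \emph{strict convention}. It consists in replacing $T_y$ by $\inf\{t\ge1:X_t=y\}$, both in (\ref{defH}) and in (\ref{words}), and it increases $H$ by at most 1.

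\begin{thm}\label{general}
Under either convention, let $A$ be a task and $m=\e\tau_A$. Then $m<\infty$ and $\tau_A\cx S_m$. The bounds of Corollary $\ref{tails}$ hold for $\tau_A$.
\end{thm}

Higman's lemma \cite{hi} states that any set of words over a finite alphabet has finitely many minimal elements for the subsequence order. Hence, for a finite irreducible chain, Theorem \ref{general} applies to the first time at which $X_1\dots X_t$ has a given property, provided that some word has this property and that it is preserved by the insertion of letters. Examples are the time needed to visit $j$ distinct states and the time needed to visit each state $y$ at least $r_y$ times. Another is the time needed by a simple random walk to traverse every edge of a graph, which is a task for the chain of its successive oriented edges.

It matters that the targets in (\ref{defH}) are points rather than sets. Let the $X_t$ be independent and uniform on $\{1,\dots,k\}\times\{0,1\}$. Each of the sets $\{(i,\varepsilon_i):i\le k\}$, $\varepsilon\in\{0,1\}^k$, has mean hitting time at most 2. All of them have been hit precisely when both $(i,0)$ and $(i,1)$ have appeared for some $i$. As in the birthday problem, the mean and the standard deviation of this time are both of order $\sqrt k$.

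\section{The convex order and the mean remaining time}\label{tools}

\subsection{Comparison lemmas}\label{comparison}

We use the following standard facts, see Section 3.A of \cite{ss}. The relation $Y\cx Z$ holds if and only if $\e Y=\e Z$ and $\e(Y-t)_+\le\e(Z-t)_+$ for all $t\in\mathbb R$. In particular, it suffices to test convex Lipschitz functions. The relation is preserved by mixtures and by the addition of an independent integrable variable to both sides.

For $z\in[0,H]$, let $D_z$ be a variable which is exponential with mean $H$ with probability $z/H$, and is equal to $0$ otherwise. Thus
\begin{equation}\label{stoploss}
\e(D_z-t)_+=ze^{-t/H}=H\,\p(D_z>t)\,,\qquad t\ge0\,.
\end{equation}
The law of $D_z$ is an affine function of $z$. In sums such as $S_a+D_z$, the terms are always taken independent. Our first lemma is a variant of the classical comparison between an exponential law and a law which is `new better than used in expectation', see \cite{ss}.

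\begin{lemma}\label{residual}
Let $W\ge0$ be integrable and such that $\e(W-t)_+\le H\,\p(W>t)$ for all $t\ge0$. Then $z=\e W$ is at most $H$, and $W\cx D_z$.
\end{lemma}

\begin{proof}
Taking $t=0$ gives $z\le H$. The function $\varphi(t)=\e(W-t)_+$ is absolutely continuous, and $\varphi'(t)=-\p(W>t)\le-\varphi(t)/H$ for almost every $t\ge0$. Hence $\varphi(t)\le ze^{-t/H}=\e(D_z-t)_+$ for $t\ge0$. For $t<0$, both $\varphi(t)$ and $\e(D_z-t)_+$ are equal to $z-t$.
\end{proof}

\begin{lemma}\label{shift}
If $0\le z\le z'\le H$, then $D_{z'}\cx S_{z'-z}+D_z$.
\end{lemma}

\begin{proof}
Let $f$ be convex and Lipschitz, and set $g(k)=\e f(H(\xi_1+\dots+\xi_k))$, $k\ge0$. The function $t\mapsto\e f(t+H\xi_1)-f(t)$ is nondecreasing, and therefore so is the sequence $g(k+1)-g(k)$. It follows that
\[g(k)\ge g(0)+k\big(g(1)-g(0)\big)\,,\qquad k\ge0\,.\]
Now $\e f(S_{z'-z}+D_z)=\e g(M)$, where $M$ is the sum of a Poisson variable with mean $(z'-z)/H$ and an independent Bernoulli variable with mean $z/H$. Since $\e M=z'/H$,
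\[\e g(M)\ge g(0)+\frac{z'}H\big(g(1)-g(0)\big)=\e f(D_{z'})\,.\qedhere\]
\end{proof}

\begin{lemma}\label{chernoff}
Any nonnegative variable $Y$ such that $Y\cx S_m$ satisfies the bounds stated for $\tau$ in Corollary $\ref{tails}$.
\end{lemma}

\begin{proof}
If $m=0$, then $Y=0$ and there is nothing to prove. Let $m>0$. The variance bound follows from (\ref{laplace}), with $f(x)=(x-m)^2$. For $t>0$, put $q=(1-\sqrt{m/t})/H$, so that $q<1/H$. By (\ref{laplace}),
\[\e e^{q(Y-t)}\le\exp\Big(\frac{mq}{1-qH}-qt\Big)=\exp\big(q(\sqrt{mt}-t)\big)=\exp\big(-(\sqrt t-\sqrt m)^2/H\big)\,.\]
As $q$ has the sign of $t-m$, Markov's inequality gives (\ref{up}) and (\ref{low}). The case $t=0$ is obtained by letting $t$ decrease to $0$.
\end{proof}

\subsection{Decomposing a task}\label{decomposing}

From now on, all the arguments hold under both conventions. By (\ref{defH}), (\ref{words}) and the strong Markov property, $\e_xT_w$ is at most $H$ times the length of $w$. All completion times are therefore integrable.

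Let $w=y_1\dots y_k$. By induction on $k$, we have $T_w\le t$ if and only if there are times $0\le t_1\le\dots\le t_k\le t$ such that $X_{t_i}=y_i$ for all $i$. Under the strict convention the condition on the times is $0<t_1<\dots<t_k\le t$. In continuous time, we use here that $X_{T_y}=y$, by right continuity. This description gives two pathwise properties:
\begin{itemize}
\item[(P1)] if $v$ is a suffix of $w$, then $T_v\le T_w$;
\item[(P2)] for every time $s$, $T_w\le s+T_w\circ\theta_s$, with equality if $w$ is nonempty and $s<T_{y_1}$.
\end{itemize}

For $y\in K$, let $w^y$ be the word $w$ deprived of its first letter if this letter is $y$, and let $w^y=w$ otherwise. The task
\[A^y=\{w^y:w\in A\}\]
is what remains of $A$ after a visit to $y$. We have $T_w\le T_y+T_{w^y}\circ\theta_{T_y}$, by (\ref{words}) if $w$ begins with $y$ and by (P2) otherwise. Hence
\begin{equation}\label{detour}
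\tau_A\le T_y+\tau_{A^y}\circ\theta_{T_y}\,,\qquad y\in K\,.
\end{equation}

Suppose that $A$ does not contain the empty word. Let $U$ be the set of first letters of the words of $A$, and let
\begin{equation}\label{defR}
R=\min_{y\in U}T_y\,.
\end{equation}
Then $X_R\in U$. On the event $\{X_R=y\}$ we have $R=T_y$, and $R<T_{y'}$ for all $y'\in U\setminus\{y\}$. Thus (\ref{words}) and the equality case of (P2) give
\begin{equation}\label{step}
\tau_A=R+\tau_{A^y}\circ\theta_R\qquad\mbox{on }\{X_R=y\}\,,\quad y\in U\,.
\end{equation}

\subsection{An interval containing the mean remaining time}\label{interval}

To each task $A$ we attach the function $u_A$ and the level $a_A\ge0$ defined by
\[u_A(x)=\e_x\tau_A\,,\qquad a_A=\inf_{y\in K}u_{A^y}(y)\,.\]
The next lemma is the heart of the argument. While the current task is $A$, the mean remaining time lies in $[a_A,a_A+H]$. It is still in this interval just after the task has changed to $A^y$, and the new interval is no higher than the old one.

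\begin{lemma}\label{window}
For every task $A$,
\begin{itemize}
\item[$(i)$] $a_A\le u_A(x)\le a_A+H$, for all $x\in V$;
\item[$(ii)$] $a_{A^y}\le a_A\le u_{A^y}(y)\le a_{A^y}+H$, for all $y\in K$.
\end{itemize}
\end{lemma}

\begin{proof}
If $A$ contains the empty word, then so does each $A^y$, and $u_A=a_A=0$. Otherwise, (\ref{step}) and the strong Markov property give
\begin{equation}\label{mean}
u_A(x)=\e_xR+\sum_{y\in U}\p_x(X_R=y)\,u_{A^y}(y)\ge a_A\,.
\end{equation}
On the other hand, (\ref{detour}) gives $u_A(x)\le H+u_{A^y}(y)$ for every $y\in K$. Taking the infimum over $y$ completes the proof of $(i)$.

In $(ii)$, the second inequality is the definition of $a_A$ and the third is $(i)$ for the task $A^y$. To prove the first one, let $y'\in K$ and $w\in A$. We claim that $(w^y)^{y'}$ is a suffix of $w^{y'}$. The two words are equal if $w^y=w$. If not, the former is obtained by removing at least one initial letter of $w$ and the latter by removing at most one, which proves the claim. By (P1),
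\[u_{(A^y)^{y'}}(y')\le u_{A^{y'}}(y')\,,\]
and the infimum over $y'$ gives $a_{A^y}\le a_A$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{general}}

We prove by induction a more precise statement, which keeps track of the position of $u_A(x)$ in its interval.

\begin{proposition}\label{induction}
For every task $A$ and every $x\in V$, under $\p_x$,
\[\tau_A\cx S_{a_A}+D_{u_A(x)-a_A}\,.\]
\end{proposition}

\begin{proof}
The right hand side is well defined by Lemma \ref{window} $(i)$. We argue by induction on the sum of the lengths of the words of $A$. If $A$ contains the empty word, both sides vanish. Otherwise, let $U$ and $R$ be as in (\ref{defR}), and put
\[a=a_A\,,\qquad z(y)=u_{A^y}(y)-a\,,\qquad z'(y)=u_{A^y}(y)-a_{A^y}\,,\qquad y\in U\,.\]
Then $z'(y)-z(y)=a-a_{A^y}$, and $0\le z(y)\le z'(y)\le H$ by Lemma \ref{window} $(ii)$.

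For $y\in U$, the total length of $A^y$ is strictly smaller than that of $A$. The induction hypothesis, Lemma \ref{shift} and the independence and stationarity of the increments of $S$ show that, under $\p_y$,
\begin{equation}\label{common}
\tau_{A^y}\cx S_{a_{A^y}}+D_{z'(y)}\cx S_a+D_{z(y)}\,.
\end{equation}
The compound Poisson term on the right no longer depends on $y$.

On an extension of the probability space, let $D$ be a variable whose conditional law given $X$ is that of $D_{z(X_R)}$. Put $W=R+D$, and take $S_a$ independent of $(X,D)$. Let $f$ be convex and Lipschitz. We use (\ref{step}), the strong Markov property at $R$, and (\ref{common}) with the convex functions $f(r+\cdot)$, $r\ge0$. This gives $\e_xf(\tau_A)\le\e_xf(R+S_a+D)$, that is,
\begin{equation}\label{reduction}
\tau_A\cx S_a+W\,.
\end{equation}
Moreover, (\ref{mean}) can be written as
\begin{equation}\label{meanW}
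\e_{x'}\big[R+z(X_R)\big]=u_A(x')-a\,,\qquad x'\in V\,.
\end{equation}
In particular $\e_xW=u_A(x)-a$.

Let us check that $W$ satisfies the assumption of Lemma \ref{residual}. Fix a real number $t\ge0$. Conditioning on $X$ and applying (\ref{stoploss}) at the point $t-R$, we get
\begin{equation}\label{after}
\e_x\big[(W-t)_+\,;R\le t\big]=H\,\p_x(W>t,\,R\le t)\,.
\end{equation}
Set $s=t$ in continuous time and $s=\lfloor t\rfloor$ in discrete time, so that $\{R>t\}=\{R>s\}$. On this event we have $W>t$, $R=s+R\circ\theta_s$ and $X_R=X_R\circ\theta_s$. The Markov property at time $s$, (\ref{meanW}) and Lemma \ref{window} $(i)$ now give
\begin{align}
\e_x\big[(W-t)_+\,;R>t\big]&\le\e_x\big[R-s+z(X_R)\,;R>s\big]\nonumber\\
&=\e_x\big[u_A(X_s)-a\,;R>s\big]\le H\,\p_x(W>t,\,R>t)\,.\label{before}
\end{align}
The sum of (\ref{after}) and (\ref{before}) is the required inequality. Hence $W\cx D_{u_A(x)-a}$, and we conclude by (\ref{reduction}).
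\end{proof}

We integrate Proposition \ref{induction} with respect to the initial distribution. The level $a_A$ does not depend on $x$, and the law of $D_z$ is affine in $z$. Therefore, under $\p$,
\[\tau_A\cx S_{a_A}+D_{m-a_A}\,.\]
Lemma \ref{shift} with $z=0$ gives $D_{m-a_A}\cx S_{m-a_A}$, whence $\tau_A\cx S_m$. The last assertion of the theorem is Lemma \ref{chernoff}.\qed

\subsection{Proofs of Theorem \ref{cover} and Corollary \ref{tails}}

Suppose first that $K$ is finite, and let $A$ be the set of its orderings. Every $w\in A$ satisfies $T_w\ge\tau$, with equality when $w$ lists the points of $K$ in the order of their first visits. So $\tau=\tau_A$, and Theorem \ref{general} applies.

If $K$ is infinite, let $K_n$ be finite sets increasing to $K$, let $\tau^{(n)}$ be their cover times and let $m^{(n)}=\e\tau^{(n)}$. Then $\tau^{(n)}\uparrow\tau$ and $m^{(n)}\uparrow m$. The orderings of $K_n$ form a task, so that $\tau^{(n)}\cx S_{m^{(n)}}$. If $m<\infty$, monotone convergence gives $\e(\tau-t)_+\le\e(S_m-t)_+$ for all $t$, and hence $\tau\cx S_m$. If $m=\infty$, then for fixed $t$ and large $n$, Lemma \ref{chernoff} gives
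\[\p(\tau\le t)\le\p(\tau^{(n)}\le t)\le\exp\Big(-\big(\sqrt{m^{(n)}}-\sqrt t\big)^2/H\Big)\,,\]
which tends to $0$. This proves Theorem \ref{cover}, and Corollary \ref{tails} follows from Lemma \ref{chernoff}.\qed

\subsection{Proof of Theorem \ref{sharp}}

For large $n$, put
\[k=\lceil\lambda n/\log n\rceil\,,\qquad b=n^2\,,\qquad L=b^2/k\sim\lambda^{-1}n^3\log n\,.\]
Take two disjoint complete graphs, with vertex sets $I$ and $J$ of sizes $n$ and $b$. The graph $G_n$ is obtained by joining one vertex $o\in I$ to $k$ distinct vertices of $J$, and the walk starts at $o$. We shall see that the walk makes an asymptotically Poisson number of excursions into $J$ while it covers $I$, and that these excursions account for the cover time on the scale $L$.

\medskip

\noindent\emph{Excursions into $J$.} Started at $x\in J$, and until time $T_o$, the walk moves as the simple random walk on the complete graph $J$, except that each step from a neighbour of $o$ is diverted to $o$ with probability $1/b$. Hence $\p_x(T_o=1)\le1/b$. For $j\ge1$, given $\{T_o>j\}$ and $X_{j-1}$, the vertex $X_j$ is uniform on $J\setminus\{X_{j-1}\}$. It follows that
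\[\frac{k-1}{b(b-1)}\le\p_x(T_o=j+1\mid T_o>j)\le\frac k{b(b-1)}\,,\qquad j\ge1\,.\]
Both bounds are equivalent to $1/L$. So, uniformly in $x\in J$, we have $\e_xT_o\sim L$, and $T_o/L$ converges in law to an exponential variable with mean 1.

The complete graph on $b$ vertices has mean cover time at most $b(1+\log b)$. Choose $t_n$ such that $b\log b=o(t_n)$ and $t_n=o(L)$. With probability tending to 1, the first excursion into $J$ lasts more than $t_n$ steps and covers $J$ within $t_n$ steps. Before this excursion, the walk makes on average $(n-1)/k$ excursions from $o$ inside $I$, each of mean length $n$. The mean entrance time of $J$ from $o$ is therefore
\begin{equation}\label{entrance}
1+n(n-1)/k=o(L)\,.
\end{equation}
Thus the cover time of $J$, divided by $L$, tends to $0$ in probability.

\medskip

\noindent\emph{Covering $I$.} The steps made along the edges of $I$ form a simple random walk $Y$ on the complete graph $I$. Before each step of $Y$ from $o$, the walk $X$ makes a geometric number of excursions into $J$, with mean $k/(n-1)\sim\lambda/\log n$. The walk $Y$, these numbers and the successive excursions into $J$ are mutually independent.

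Let $C_n$ be the cover time of $Y$. By the coupon collector's theorem, $C_n/(n\log n)\to1$ in probability. The times between the visits of $Y$ to $o$ are independent, with mean $n$ and variance at most $n^2$. By Chebyshev's inequality, the number of steps of $Y$ from $o$ before time $C_n$ is $(1+o(1))\log n$ in probability. The number of excursions into $J$ made before $I$ is covered therefore converges in law to a Poisson variable with mean $\lambda$, and it is independent of their durations. The time at which $X$ covers $I$ is the sum of these durations and of $C_n$, and $C_n/L\to0$ in probability. Since $\tau_n$ is the larger of the cover times of $I$ and $J$, we obtain
\begin{equation}\label{limit}
\tau_n/L\longrightarrow S^1_\lambda\qquad\mbox{in law.}
\end{equation}

\medskip

\noindent\emph{Hitting times.} We have $\e_xT_o=n-1$ for $x\in I\setminus\{o\}$, so that $\max_x\e_xT_o\sim L$. Since $\e_xT_y\le\e_xT_o+\e_oT_y$, the equivalence $H_n\sim L$ will follow from $\max_y\e_oT_y=o(L)$.

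Let $y\in I\setminus\{o\}$. The walk $Y$ needs $n-1$ steps on average to reach $y$. At most 2 of them, on average, start from $o$, because each excursion of $Y$ from $o$ visits $y$ with probability at least $1/2$. Hence
\[\e_oT_y\le n-1+\frac{2k}{n-1}\,(1+o(1))L=o(L)\,.\]
Now let $y\in J$. A step from $J\setminus\{y\}$ leads to $y$ with probability at least $1/b$, and to $o$ with probability at most $1/b$. Before $T_y$, the mean number of steps from $J$ is thus at most $b$, and the mean number of steps from $J$ to $o$ is at most 1. By (\ref{entrance}),
\[\e_oT_y\le b+2\big(1+n(n-1)/k\big)=o(L)\,.\]
So $H_n\sim L$, and (\ref{limit}) holds with $H_n$ in place of $L$.

\medskip

\noindent\emph{Moments and constants.} The sequence $m_n/H_n$ is bounded, for otherwise (\ref{low}) would contradict the tightness of $\tau_n/H_n$. By Theorem \ref{cover} and (\ref{laplace}), the expectations $\e\exp(\tau_n/(2H_n))$ are then bounded, and all the moments of $\tau_n/H_n$ converge. In particular, $m_n/H_n\to\lambda$ and $\Var\tau_n/(m_nH_n)\to2$.

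Finally, suppose that (\ref{up}) holds for all graphs with the right hand side $C\exp(-c(\sqrt t-\sqrt m)^2/H)$. Letting $n\to\infty$, we get
\[\p\Big(\sqrt{S^1_\lambda}-\sqrt\lambda>s\Big)\le Ce^{-cs^2}\,,\qquad s,\lambda>0\,.\]
By the central limit theorem, $\sqrt{S^1_\lambda}-\sqrt\lambda$ converges in law, as $\lambda\to\infty$, to a centered Gaussian variable with variance $1/2$. The tail of this variable is $\exp(-(1+o(1))s^2)$ as $s\to\infty$, so that $c\le1$. The same argument applies to (\ref{low}).\qed

\end{document}
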